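\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\mf}{\mathfrak}

\title{Rational points on conic bundles with a quadratic degenerate fibre}
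\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Colliot-Th\'el\`ene and Sansuc on the Brauer--Manin obstruction for conic bundles over $\PP^1_\Q$ that have any number of degenerate fibres over rational points and a further one over a point of degree two. The result extends to fibrations of higher dimension. The main tool is a substitute for Schinzel's hypothesis, for one binary quadratic form and arbitrarily many linear forms, which we derive from a concentration estimate for primes along multiplicative translates in a quadratic ring of integers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Brauer--Manin obstruction on conic bundles}
A basic question in Diophantine geometry is whether local solutions of a system of equations can be approximated by rational ones. For a smooth projective variety $V$ over $\Q$, Manin observed that $V(\Q)$ lies in the closed set $V(\A)^{\Br}$ of adelic points orthogonal to the Brauer group $\Br V$. This suggests the following notion.

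\begin{definition}
We say that $V$ has \emph{property} (BM) if $V(\Q)$ is dense in $V(\A)^{\Br}$.
\end{definition}

Colliot-Th\'el\`ene and Sansuc \cite{CTS80} conjectured that all geometrically rational surfaces have property (BM). A central case is that of \emph{conic bundles}, that is, smooth projective surfaces with a morphism to $\PP^1$ whose fibres are plane conics. Here the conjecture follows from Schinzel's hypothesis \cite{CTS82,CTSD,CTSkSD}. It is known unconditionally when there are at most five degenerate geometric fibres (see \cite{CTSSD,CT90,SaSk}), and for some surfaces with six \cite{SD}.

Browning, Matthiesen and Skorobogatov \cite{BMS} used the nilpotent circle method of Green and Tao \cite{GT} to allow any number of degenerate fibres, provided that \emph{all of them lie over rational points}. Their theorem was extended to more general fibrations in \cite{HSW,BM,HW,Ma}, under the same proviso. Results that allow a non-rational point either bound the total degree of the bad points by a small constant \cite{BHB,DSW,Ir,BS,HWW}, or require a sieve of small dimension \cite{Sh}, or concern random families \cite{SS}.

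In this paper we allow a quadratic point together with arbitrarily many rational ones.

\begin{theorem}\label{th:conic}
Let $V\to\PP^1_\Q$ be a conic bundle. Suppose that its degenerate fibres lie over rational points, except possibly for one that lies over a closed point of degree two. Then $V$ has property {\rm (BM)}.
\end{theorem}

For example, the theorem applies to the conic bundles given by
\[
y^2-az^2=c\,(t^2-b)(t-e_1)\cdots(t-e_r)
\]
for every $r$. To our knowledge, Theorem \ref{th:conic} was open as soon as there are at least four rational degenerate fibres besides the quadratic one. The same method applies to cyclic norm equations.

\begin{theorem}\label{th:norm}
Let $E/\Q$ be a cyclic extension, and let $P\in\Q[t]$ be a non-zero polynomial whose irreducible factors are linear, except possibly for one of degree two. Let $V$ be a smooth projective compactification of the variety $N_{E/\Q}(\mathbf x)=P(t)\neq0$ on which $t$ extends to a morphism to $\PP^1$. Then $V$ has property {\rm (BM)}.
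\end{theorem}

Both statements follow from Theorem \ref{th:main}, which also counts the soluble fibres. The conjecture for arbitrary conic bundles is not settled here; see Section \ref{ss:further}.

\subsection{Number-theoretic tools}
Our method shares some features with the work of Donoso, Ferr\'e Moragues, Koutsogiannis and Sun \cite{DFKS} on partition regularity, which builds on \cite{FH,FKM}. There a quadratic problem is moved to a quadratic ring of integers, where its forms split into linear factors, and multiplicative information is carried by ideals. The functions involved are then divided into a Gowers uniform part, which disappears, and a structured part, which is treated on a progression $1+q\OO_K$ by a concentration estimate and an average over multipliers. Like them, we work in a quadratic ring of integers and separate a Gowers uniform part from a structured one, although no theorem of \cite{DFKS} is used.

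\subsubsection{A substitute for Schinzel's hypothesis}
Let $K$ be the residue field of the quadratic point. We view $\PP^1(\Q)$ as $K^\times/\Q^\times$. Solubility of a fibre then becomes a condition on the prime ideals dividing an element $u\in K$, together with conditions on finitely many linear forms in $u$. Theorem \ref{th:arith} produces elements that satisfy all of them. The passage to rational points follows \cite{CTSkSD,HSW}.

\subsubsection{A concentration estimate}
The condition on ideals is preserved when $u$ is multiplied by a suitable $\delta\in\OO_K$, while the linear forms are moved into general position. Proposition \ref{p:conc} shows that, after averaging over $\delta$, the primes may be replaced by their Cram\'er model in mean square.

The Cauchy--Schwarz argument behind this goes back to Daboussi and K\'atai \cite{Ka}, and was brought to quadratic rings by Frantzikinakis and Host \cite{FH}. The closest earlier work is that of Green and Sawhney \cite{GS}. They combined Type II sums over an imaginary quadratic field with Leng's Gowers norm bound \cite{Le2} to find primes $p^2+nq^2$ with $p,q$ prime. Our estimate is a Type II bound of this kind, for any number of linear forms but only in a very short range. The point is that this range suffices for rational points, because the remaining factor of $u$ can be taken to be a relative norm instead of a prime.

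\subsection{Organization of the paper}
Section \ref{s:statements} contains the general statements. In Section \ref{s:outline} we reduce them to three propositions. Section \ref{s:background} collects background, and the propositions are proved in Sections \ref{s:mult}, \ref{s:sieve} and \ref{s:conc}. We finish the proof in Section \ref{s:proof}. The Appendix supplies a Gowers norm inequality with explicit dependence on the coefficients.

\section{Precise statements of the main results}\label{s:statements}

\subsection{The main fibration result and applications}

\begin{definition}
Let $V$ be a smooth, projective, geometrically integral variety over $\Q$, and let $\pi\colon V\to\PP^1$ be a surjective morphism with geometrically integral generic fibre. We call $\pi$ a \emph{fibration}. Let $m$ be a closed point of $\PP^1$. A \emph{splitting field} of the fibre $V_m$ is the algebraic closure of $\Q(m)$ in the function field of an irreducible component of $V_m$ of multiplicity one. The fibre is \emph{split} if $\Q(m)$ is a splitting field.
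\end{definition}

\begin{theorem}\label{th:main}
Let $\pi\colon V\to\PP^1$ be a fibration and let $m_0$ be a closed point of degree two. Assume that
\begin{enumerate}
\item[(a)] $V_{m_0}$ has a component of multiplicity one;
\item[(b)] every other non-split fibre lies over a rational point and has a splitting field that is abelian over $\Q$.
\end{enumerate}
Let $\mathcal U\subseteq V(\A)$ be an open set that meets $V(\A)^{\Br}$. Then there is $C>0$ such that, for all large $T$, at least $T^2/(\log T)^C$ points $t\in\PP^1(\Q)$ of height at most $T$ have $V_t$ smooth and $V_t(\A)\cap\mathcal U\ne\emptyset$.

In particular, if $V_t(\Q)$ is dense in $V_t(\A)$ for all but finitely many $t\in\PP^1(\Q)$, then $V$ has property {\rm (BM)}.
\end{theorem}

Note that the splitting field at $m_0$ is unrestricted.

\begin{proof}[Proof of Theorems \ref{th:conic} and \ref{th:norm} assuming Theorem \ref{th:main}]
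If no quadratic point is given, choose any $m_0$ with smooth fibre. A degenerate fibre of a conic bundle is a pair of lines, so it has a splitting field of degree at most two over $\Q(m)$. Smooth conics satisfy the Hasse principle and weak approximation. This gives Theorem \ref{th:conic}.

In Theorem \ref{th:norm}, the fibres away from $\infty$ and the zeros of $P$ contain the geometrically integral variety $N_{E/\Q}(\mathbf x)=P(m)$ as an open subscheme, so they are split. Over $E$ the generic fibre has a rational point. It extends to a section, which meets every fibre in a smooth point because $V_E$ is regular. Hence (a) holds, and every fibre over a rational point has a splitting field inside $E$. Finally, since $E$ is cyclic, the equations $N_{E/\Q}(\mathbf x)=c\neq 0$ satisfy the Hasse principle and weak approximation.
\end{proof}

\subsection{Prime values of linear forms on a quadratic field}
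The arithmetic content of Theorem \ref{th:main} is the following statement. The field $K$ may be real or imaginary.

\begin{theorem}\label{th:arith}
Let $K$ be a quadratic field, let $L/K$ be a finite extension, and let $L^{\rm ab}$ be the largest abelian extension of $K$ inside $L$. Let $r\ge2$, and let $\ell_1,\dots,\ell_r\colon K\to\Q$ be pairwise linearly independent $\Q$-linear forms. There is a finite set of primes $S_0$ with the following property.

Let $S\supseteq S_0$ be a finite set of primes, let $q\in\N$ be an $S$-unit, and let $\Omega\subseteq K_\R$ be an open cone. Let $u_0\in\Omega\cap\OO_{K,S}$ satisfy $\ell_i(u_0)\ne0$ for all $i$, and suppose that $(u_0)_S$ has trivial Artin symbol in $L^{\rm ab}/K$. Then there is $C>0$ such that, for all large $T$, there are at least $T^2/(\log T)^C$ pairwise non-proportional elements $u\in(u_0+q\OO_K)\cap\Omega$ with $|u|\le T$ such that
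\begin{enumerate}
\item[(i)] each $\ell_i(u)$ is an $S$-unit times a prime number outside $S$;
\item[(ii)] each prime ideal dividing $(u)_S$ lies below a prime of $L$ of degree one.
\end{enumerate}
\end{theorem}

\subsection{Notation}
For a number field $k$, we write $\OO_k$ for its ring of integers, $\OO_{k,S}$ for its ring of $S$-integers, and $k_\R=k\otimes\R$, on which we fix a norm $|\cdot|$. A cone is a set stable under multiplication by positive reals. For $u\in k^\times$, the ideal $(u)_S$ is obtained from $(u)$ by removing the primes above $S$. A prime ideal has \emph{degree one} if its residue field is a prime field. We write $\mathrm N\mf a$ for the absolute norm of an ideal and $\NN$ for the relative norm from $L$ to $K$.

The symbol $\E$ denotes an average over a finite set, and $[H]=\{1,\dots,H\}$. For a real function $g$ supported on $[H]$ we put
\[
\|g\|_{\tilde U^s}^{2^s}=\sum_{y\in\Z,\ h\in\Z^s}\ \prod_{\omega\in\{0,1\}^s}g(y+\omega\cdot h),\qquad
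\|g\|_{U^s[H]}=\frac{\|g\|_{\tilde U^s}}{\|1_{[H]}\|_{\tilde U^s}}.
\]
In the proof of Theorem \ref{th:arith}, implied constants may depend on all the data of that theorem except $T$.

\section{An outline for the proof of the fibration result}\label{s:outline}

\subsection{Reductions}
We first deduce Theorem \ref{th:main} from Theorem \ref{th:arith}. Choose the coordinate $t$ on $\PP^1$ so that the fibre at $\infty$ is smooth and geometrically integral. Let $\theta$ be the value of $t$ at $m_0$, let $K=\Q(\theta)$, and let $L$ be a splitting field of $V_{m_0}$. Let $a_1,\dots,a_r\in\Q$ be distinct and include all rational points with non-split fibre. By adding points with split fibre we may take $r\ge2$. Let $L_i$ be an abelian splitting field of $V_{a_i}$. Let $U\subset\mathbb A^1$ be a non-empty open set, avoiding $m_0$ and the $a_i$, over which $\pi$ is smooth with geometrically integral fibres.

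The next lemma is standard (compare \cite{Sk,CTSkSD}).

\begin{lemma}\label{l:local}
There is a finite set of primes $S_1$ such that, for $p\notin S_1$ and $t\in U(\Q)$, we have $V_t(\Q_p)\ne\emptyset$ whenever both of the following hold:
\begin{itemize}
\item if $v_p(t-a_i)>0$, then $p$ splits completely in $L_i$;
\item every prime $\mf p\mid p$ of $K$ with $v_{\mf p}(t-\theta)>0$ lies below a prime of $L$ of degree one.
\end{itemize}
\end{lemma}

\begin{proof}
For each closed point $m\in\mathbb A^1\setminus U$, fix a component of $V_m$ of multiplicity one, with splitting field $L_m$. We use $L$ and the $L_i$ at $m_0$ and the $a_i$, and $L_m=\Q(m)$ at the other points. The points of this component at which $\pi$ is smooth form a geometrically integral $L_m$-variety $Y_m$. For $S_1$ large, we can spread out $\pi$ and the $Y_m$ over $\Z[1/S_1]$ with these properties preserved. We also arrange that $\pi$ is smooth with geometrically integral fibres away from the closures of the points $m$, and that these closures are $\operatorname{Spec}\OO_{\Q(m),S_1}$.

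By Hensel's lemma, it is enough to find an $\F_p$-point above the reduction $\bar t$ of $t$ at which $\pi$ is smooth. If $\bar t$ lies on none of the closures, the Lang--Weil estimate gives one, after enlarging $S_1$ independently of $t$. Otherwise $\bar t$ is a prime of degree one of some $\Q(m)$. By hypothesis it lies below a prime $\mf P$ of $L_m$ of degree one, and we apply the Lang--Weil estimate to the reduction of $Y_m$ modulo $\mf P$.
\end{proof}

We also need Harari's formal lemma.

\begin{lemma}[{\cite[Corollaire 2.6.1]{Ha}}]\label{l:formal}
Let $W$ be a dense open subset of $V$ and let $\mathcal G\subset\Br W$ be a finite subgroup. Let $(P_v)\in\prod_vW(\Q_v)$ be orthogonal to $\mathcal G\cap\Br V$. For every finite set of places $\Sigma_0$ there are a finite set $\Sigma\supseteq\Sigma_0$ and points $M_v\in W(\Q_v)$, $v\in\Sigma$, such that $M_v=P_v$ for $v\in\Sigma_0$ and $\sum_{v\in\Sigma}\inv_v\alpha(M_v)=0$ for all $\alpha\in\mathcal G$.
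\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:main} assuming Theorem \ref{th:arith}]
Write each $u\in K$ as $u=\lambda-\mu\theta$ with $\lambda,\mu\in\Q$, and put
\[
t(u)=\lambda/\mu,\qquad \ell_i(u)=\lambda-\mu a_i .
\]
The forms $\ell_i$ are pairwise linearly independent. Let $W=\pi^{-1}(U)$. Let $\mathcal G\subset\Br W$ be the finite group generated by the pull-backs of the classes
\[
(\chi,t-a_i)\quad\text{and}\quad \operatorname{cor}_{K/\Q}(\chi',t-\theta),
\]
where $\chi$ and $\chi'$ run over the characters of $\Gal(L_i/\Q)$ and $\Gal(L^{\rm ab}/K)$ respectively.

Take $(P_v)\in\mathcal U\cap V(\A)^{\Br}$. We may assume that $\mathcal U=\prod_v\mathcal U_v$, with $\mathcal U_v=V(\Q_v)$ for almost all $v$. Move each $P_v$ slightly into $W(\Q_v)\cap\mathcal U_v$, without changing the values of the finite group $\mathcal G\cap\Br V$.

Choose a finite set $\Sigma_0$ containing $\infty$, the sets $S_0$ and $S_1$, the primes ramified in $L$ or in some $L_i$, and the places with $\mathcal U_v\ne V(\Q_v)$. We take it so large that, away from $\Sigma_0$, the $a_i$ are integral and $1,\theta$ is an integral basis of $K$. Lemma \ref{l:formal} gives $\Sigma=S\cup\{\infty\}$ and points $M_v\in\mathcal U_v$. With $t_v=\pi(M_v)$, we have
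\begin{equation}\label{e:rec}
\sum_{v\in\Sigma}\inv_v(\chi,t_v-a_i)=0,\qquad
\sum_{v\in\Sigma}\sum_{w\mid v}\inv_w(\chi',t_v-\theta)=0
\end{equation}
for all $i,\chi,\chi'$.

Let $I\subset U(\R)$ be a small open interval around $t_\infty$, and set
\[
\Omega=\{\mu(t-\theta):\mu>0,\ t\in I\}.
\]
By strong approximation there is a coset $u_0+q\OO_K\subset\OO_{K,S}$, with $q$ an $S$-unit, whose elements are as close as we wish to $t_p-\theta$ in $K\otimes\Q_p$ for all $p\in S$. An open cone meets every coset of a lattice, so we may take $u_0\in\Omega$. If $I$ is small and the approximation is close enough, then every $u\in(u_0+q\OO_K)\cap\Omega$ has the following two properties.

First, $t(u)$ is close to $t_v$ for $v\in\Sigma$. Since $\pi$ is smooth at $M_v$, the implicit function theorem shows that $V_{t(u)}(\Q_v)$ meets $\mathcal U_v$ for these $v$.

Second, \eqref{e:rec} remains true with $\ell_i(u)$ in place of $t_v-a_i$ and $u$ in place of $t_v-\theta$. Indeed, the local invariants are locally constant, and those at infinity are unchanged by positive scalars. By global reciprocity, the corresponding sums over the places outside $\Sigma$ also vanish. This says that $(\ell_i(u))_S$ has trivial Artin symbol in $L_i/\Q$, and that $(u)_S$ has trivial Artin symbol in $L^{\rm ab}/K$.

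In particular, $u_0$ satisfies the hypotheses of Theorem \ref{th:arith}. Let $u$ be one of the elements it provides, and let $t=t(u)\in U(\Q)$. The unique prime outside $S$ dividing $\ell_i(u)$ has trivial Artin symbol, so it splits completely in $L_i$. Let $p\notin S$. As $\mu$ is integral at $p$, the condition $v_p(t-a_i)>0$ implies $p\mid\ell_i(u)$. Likewise $v_{\mf p}(t-\theta)>0$ implies $\mf p\mid u$ for $\mf p\mid p$. Thus Lemma \ref{l:local} gives $V_t(\Q_p)\ne\emptyset$, and $V_t(\A)$ meets $\mathcal U$.

Non-proportional elements $u$ give distinct points $t$, of height $O(|u|)$. This proves the lower bound, and the last assertion of the theorem follows from it.
\end{proof}

\subsection{A further break down for Theorem \ref{th:arith}}\label{ss:setup}
Put $n=[L:K]$ and $\kappa=2n+2r$. Write $\ell_i(u)=\Tr_{K/\Q}(\alpha_iu)$ with $\alpha_i\in K^\times$. Then $\alpha_i/\alpha_j\notin\Q$ for $i\ne j$. We let $S_0$ consist of the primes $p\le2\kappa$, the primes ramified in $L/\Q$, and the primes above which some $\alpha_i$ is not a unit.

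Multiplying $u_0$ and $q$ by a positive $S$-unit, we may assume that $u_0\in\OO_K$. Let $c_i\in\Q$ be the $S$-unit for which $\ell_i(u_0)/c_i$ is a positive integer prime to $S$, and put $\psi_i=\ell_i/c_i$. We shrink $\Omega$ around the ray through $u_0$, and replace $q$ by a multiple that is an $S$-unit divisible by every prime of $S$, so that
\begin{equation}\label{e:psi}
\psi_i>0\ \text{on }\Omega,\qquad \psi_i\ \text{takes integer values prime to $S$ on }u_0+q\OO_K.
\end{equation}

We look for $u$ in the form $\delta u_1\NN(\xi)$. The element $u_1$ corrects the ideal class, and $\delta$ runs over a small set of multipliers. By a \emph{box} we mean a compact parallelepiped in $L_\R^\times$ with non-empty interior, whose edges are parallel to a fixed integral basis of $L$.

\begin{proposition}\label{p:mult}
There is $u_1\in u_0+q\OO_K$ such that $(u_1)_S$ is a prime ideal lying below a prime of $L$ of degree one. Moreover, there are a compact set $\mathcal C\subset K_\R^\times$ and a finite family of boxes with the following property. For every large $D$ there are a finite set $\Delta\subset(1+q\OO_K)\cap D\mathcal C$ and a box $\mathcal R$ in the family such that
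\begin{enumerate}
\item[(i)] $|\Delta|\ge D$;
\item[(ii)] the elements of $\Delta$ generate distinct prime ideals of degree one, with norm larger than $D^2$, that split completely in $L$;
\item[(iii)] $\delta u_1\NN(\xi)\in\Omega$ for all $\delta\in\Delta$ and $\xi\in\mathcal R$.
\end{enumerate}
\end{proposition}

Let $x$ be large, and set
\[
b=4n^2+2r+2\kappa+2,\qquad D=(\log x)^b,\qquad y=x^{1/n}.
\]
Take $\Delta$ and $\mathcal R$ from Proposition \ref{p:mult}. Let $\mathcal A=(1+q\OO_L)\cap y\mathcal R$, and let $\Xi$ be the set of $\xi\in\mathcal A$ all of whose prime ideal factors have degree one. For $\gamma\in1+q\OO_K$ put
\[
w(\gamma)=\#\{\xi\in\Xi:\NN(\xi)=\gamma\}.
\]
If $\delta\in\Delta$ and $\xi\in\mathcal A$, then $u=\delta u_1\NN(\xi)$ lies in $(u_0+q\OO_K)\cap\Omega$ and $|u|\ll Dx$. We can therefore fix an integer $H\asymp Dx$ such that $\psi_i(u)\in[H]$ for all these $u$ and all $i$. If $\xi\in\Xi$, then $u$ also satisfies condition (ii) of Theorem \ref{th:arith}.

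It remains to make the $\psi_i(u)$ prime. Put $z=\exp((\log H)^{1/10})$. Define functions on $\Z$, vanishing outside $[H]$, by
\[
f(m)=1_{m\text{ is prime}}\log m,\qquad f^\sharp(m)=\prod_{p<z}\frac{p}{p-1}1_{p\nmid m}\qquad(m\in[H]).
\]
Both are $O(\log x)$. For $u\in u_0+q\OO_K$ let
\[
F(u)=\prod_{i=1}^rf(\psi_i(u)),\qquad F^\sharp(u)=\prod_{i=1}^rf^\sharp(\psi_i(u)).
\]
We split $F$ into the structured part $F^\sharp$ and the remainder. The structured part is large for each multiplier separately.

\begin{proposition}\label{p:struct}
Uniformly for $\delta\in\Delta$,
\[
\sum_{\gamma\in1+q\OO_K}w(\gamma)F^\sharp(\delta u_1\gamma)\gg x^2(\log x)^{-\kappa}.
\]
\end{proposition}

The remainder becomes small once we average over the multipliers. The weight $w$ does not appear in this estimate.

\begin{proposition}\label{p:conc}
We have
\[
\sum_{\gamma\in1+q\OO_K}\Big|\E_{\delta\in\Delta}(F-F^\sharp)(\delta u_1\gamma)\Big|^2\ll x^2(\log x)^{2r-b}.
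\]
\end{proposition}

\section{Number theoretical background}\label{s:background}

The deep input of the paper is the following theorem of Leng. Its proof uses the inverse theorem of Leng, Sah and Sawhney \cite{LSS}. The model is that of Tao and Ter\"av\"ainen \cite{TT}, and the case $s=3$ appeared in \cite{Le1}.

\begin{theorem}[{\cite[Theorem 6]{Le2}}]\label{th:leng}
Let $\Lambda$ be the von Mangoldt function, and let $f^\sharp$ be defined as above with $z=\exp((\log H)^{1/10})$. For every $s\ge2$ and $A>0$,
\[
\|\Lambda1_{[H]}-f^\sharp\|_{U^s[H]}\ll_{s,A}(\log H)^{-A}.
\]
\end{theorem}

The function $\Lambda1_{[H]}-f$ is $O(\log H)$ and is supported on $O(H^{1/2})$ integers, so its $U^s[H]$ norm is $O(H^{-c})$ for some $c=c(s)>0$. Hence
\begin{equation}\label{e:leng}
\|f-f^\sharp\|_{U^s[H]}\ll_{s,A}(\log H)^{-A}.
\end{equation}

We use the fundamental lemma of the sieve in the following form.

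\begin{lemma}[{see \cite[Fundamental Lemma 6.3]{IK}}]\label{l:fund}
Let $\mathcal A$ be a finite set, with a subset $\mathcal A_p$ for each prime $p\notin S$. For squarefree $d$ prime to $S$ write
\[
\Big|\bigcap_{p\mid d}\mathcal A_p\Big|=g(d)M+R_d,
\]
where the empty intersection is $\mathcal A$, and $g$ is multiplicative with $0\le g(p)\le\min(\kappa/p,1/2)$. If $\sigma=\log Z/\log z$ is large enough in terms of $\kappa$, then the number of elements lying in no $\mathcal A_p$ with $p<z$ is
\[
\big(1+O_\kappa(e^{-\sigma})\big)M\prod_{p<z,\ p\notin S}(1-g(p))+O\Big(\sum_{d\le Z}|R_d|\Big).
\]
\end{lemma}

We conclude with two elementary counts.

\begin{lemma}\label{l:count}
\begin{enumerate}
\item[(i)] A non-zero ideal $\mf A$ of $\OO_L$ contains $O(x^2/\mathrm N\mf A)$ elements of $y\mathcal R$.
\item[(ii)] We have $\sum_\gamma w(\gamma)^2\ll x^2(\log x)^{4n^2}$.
\end{enumerate}
\end{lemma}

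\begin{proof}
A non-zero element of $\mf A$ has absolute norm at least $\mathrm N\mf A$. Hence distinct elements of $\mf A$ are at distance $\gg(\mathrm N\mf A)^{1/2n}$ in $L_\R$. Since $0\notin y\mathcal R$, the count in (i) is zero unless $\mathrm N\mf A\ll y^{2n}=x^2$. In that case (i) follows by packing balls.

If two elements of $y\mathcal R$ generate the same ideal, their ratio is a unit in a fixed compact set. So each ideal has $O(1)$ generators in $y\mathcal R$. Elements with the same relative norm generate ideals with the same absolute norm $m\ll x^2$. There are at most $d_{2n}(m)$ ideals of norm $m$, where $d_{2n}$ is the $2n$-fold divisor function. Thus
\[
\sum_\gamma w(\gamma)^2\ll\sum_{m\ll x^2}d_{2n}(m)^2\ll x^2(\log x)^{4n^2}.\qedhere
\]
\end{proof}

\section{Construction of the multipliers}\label{s:mult}

In this section, ray classes are taken modulo $q$ and all real places. Let $G$ be the identity component of $K_\R^\times$. It contains every totally positive element of $K^\times$.

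\begin{proof}[Proof of Proposition \ref{p:mult}]
We begin with $u_1$. The norms of ideals of $L$ prime to $q$ define a subgroup of the ray class group of $K$. Let $K'$ be its class field. Every prime of $L$ of degree one that is prime to $q$ lies above a prime that splits completely in $K'$, and so it splits completely in $LK'/L$. By Chebotarev's theorem $LK'=L$, that is, $K'\subseteq L^{\rm ab}$.

It follows that $(u_0)_S$ has trivial Artin symbol in $K'/K$. It therefore lies in the ray class of $\NN(\mf A)$ for some ideal $\mf A$ of $L$ prime to $q$. Choose a prime $\mf P$ of degree one in the ray class of $\mf A$. Then $\mf p_1=\NN(\mf P)$ is a prime ideal, and
\[
\mf p_1=(\beta)\,(u_0)_S
\]
for some totally positive $\beta$ that is multiplicatively congruent to $1$ modulo $q$. The element $u_1=\beta u_0$ is integral and congruent to $u_0$ modulo $q$. It satisfies $(u_1)_S=\mf p_1$ and $u_0/u_1\in G$.

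We turn to $\Delta$. By Chebotarev's theorem, there are $\gg D^2/\log D$ primes $\mf p$ of $K$ of degree one with $D^2<\mathrm N\mf p\le2D^2$ that split completely both in $L$ and in the ray class field of $K$. Each has a totally positive generator $\delta\equiv1\pmod q$. The totally positive units congruent to $1$ modulo $q$ form a cocompact subgroup of the elements of norm one in $G$. So we may choose the generators with $\delta/D$ in a fixed compact set $\mathcal C\subset G$.

The group $G$ is divisible and $\NN(a)=a^n$ for $a\in K_\R$, so $G\subseteq\NN(L_\R^\times)$. For each $c\in\mathcal C$ there is thus $\xi_c\in L_\R^\times$ with $c\,u_1\NN(\xi_c)=u_0\in\Omega$. By continuity, there are a neighbourhood $\mathcal V_c$ of $c$ and a box $\mathcal R_c$ around $\xi_c$ with $\mathcal V_c\,u_1\NN(\mathcal R_c)\subset\Omega$. Finitely many of the $\mathcal V_c$ cover $\mathcal C$. One of them contains $\delta/D$ for $\gg D^2/\log D$ of our generators, which is more than $D$ for large $D$. Let $\Delta$ be the set of these generators and let $\mathcal R=\mathcal R_c$. Property (iii) holds because $\Omega$ is a cone.
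\end{proof}

\section{The structured part}\label{s:sieve}

\begin{proof}[Proof of Proposition \ref{p:struct}]
Fix $\delta\in\Delta$ and a prime $p\notin S$. The ideal $(\delta u_1)_S$ is a product of two primes of degree one, and these lie above different rational primes when $x$ is large. Hence $\delta u_1\notin p\OO_K$. The trace pairing on $\OO_K/p\OO_K$ is perfect, and $\alpha_i,c_i$ are units at $p$. So each of the maps
\begin{equation}\label{e:forms}
\gamma\mapsto\psi_i(\delta u_1\gamma)\bmod p
\end{equation}
is a non-zero linear form on $\OO_K/p\OO_K$.

Let $E_p$ be the set of $\xi\in\OO_L/p\OO_L$ such that $\xi$ is not a unit or one of the forms \eqref{e:forms} vanishes at $\NN(\xi)$. Put $g(p)=|E_p|/p^{2n}$. The proportion of non-units is at most $2n/p$. Since $p$ is unramified, $\NN$ is a surjective homomorphism from $(\OO_L/p\OO_L)^\times$ to $(\OO_K/p\OO_K)^\times$. The latter group has at least $(p-1)^2$ elements, and each form \eqref{e:forms} vanishes on at most $p-1$ of them. Therefore
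\[
g(p)\le\frac{2n}{p}+\frac r{p-1}\le\frac\kappa p\le\frac12 .
\]

Let $\mathcal A_p=\{\xi\in\mathcal A:\xi\bmod p\in E_p\}$ and $M=\operatorname{vol}(\mathcal R)(y/q)^{2n}\asymp x^2$, where $\OO_L$ has covolume one. Let $d\le Z:=y^{1/4}$ be squarefree and prime to $S$. Each residue class modulo $d\OO_L$ contains $Md^{-2n}+O((y/d)^{2n-1})$ elements of $\mathcal A$. By the Chinese remainder theorem, the remainders in Lemma \ref{l:fund} satisfy $R_d\ll d\,y^{2n-1}$. Their total is $O(y^{2n-1/2})$, and $\log Z/\log z\to\infty$. The lemma and Mertens' theorem show that
\[
\gg x^2\prod_{2\kappa<p<z}\Big(1-\frac\kappa p\Big)\gg x^2(\log x)^{-\kappa}
\]
elements $\xi\in\mathcal A$ lie in no $\mathcal A_p$ with $p<z$. The implied constants do not depend on $\delta$.

Let $\xi$ be such an element. By \eqref{e:psi} and the definition of $E_p$, each $\psi_i(\delta u_1\NN(\xi))$ is an integer in $[H]$ with no prime factor below $z$. Hence $F^\sharp(\delta u_1\NN(\xi))\ge1$.

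Finally, $\xi$ has no prime factor above a prime $p<z$; for $p\in S$ this holds because $\xi\equiv1\pmod q$. So if $\xi\notin\Xi$, then $\xi$ is divisible by a prime $\mf P$ above some $p\ge z$ with $\mathrm N\mf P\ge p^2$. By Lemma \ref{l:count}(i), the number of such $\xi$ is
\[
\ll x^2\sum_{p\ge z}p^{-2}\ll x^2/z .
\]
This is negligible, because $z$ exceeds every fixed power of $\log x$.
\end{proof}

\section{The concentration estimate}\label{s:conc}

\begin{proof}[Proof of Proposition \ref{p:conc}]
Put $\Phi=F-F^\sharp$. Expanding the square, we must bound the average over $\delta,\delta'\in\Delta$ of
\[
J(\delta,\delta')=\sum_{\eta\in\OO_K}\Phi\big(\delta u_1(1+q\eta)\big)\,\Phi\big(\delta'u_1(1+q\eta)\big).
\]
If $\Phi(\delta u_1\gamma)\ne0$, then the independent forms $\psi_1,\psi_2$ take values in $[H]$ at $\delta u_1\gamma$. Thus $|\delta u_1\gamma|\ll H$. As $\delta/D\in\mathcal C$, this gives $|\gamma|\ll x$. So for every pair we have the trivial bound
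\begin{equation}\label{e:trivial}
|J(\delta,\delta')|\ll x^2(\log x)^{2r}.
\end{equation}

Call $(\delta,\delta')$ \emph{degenerate} if $\alpha_i\delta/(\alpha_j\delta')\in\Q$ for some $i,j$. The ratio of two distinct elements of $\Delta$ is never rational. Indeed, it has valuation $1$ at some split prime and valuation $0$ or $-1$ at the conjugate prime. Hence each $\delta$ is the first entry of at most $r^2$ degenerate pairs. By \eqref{e:trivial} and $|\Delta|\ge D$, these pairs contribute $O(x^2(\log x)^{2r}/D)$ to the average.

Now let $(\delta,\delta')$ be non-degenerate, and identify $\OO_K$ with $\Z^2$. Consider the $2r$ affine forms
\[
\eta\mapsto\psi_i\big(\delta u_1(1+q\eta)\big),\qquad\eta\mapsto\psi_j\big(\delta'u_1(1+q\eta)\big).
\]
They are integer valued by \eqref{e:psi}, and their linear parts have coefficients $O(D)$. Up to rational factors, these linear parts are $\Tr(\alpha_i\delta u_1\eta)$ and $\Tr(\alpha_j\delta'u_1\eta)$. Two forms $\Tr(a\eta)$ and $\Tr(a'\eta)$ with $a,a'\in K^\times$ are proportional only if $a/a'\in\Q$. So the $2r$ linear parts are pairwise linearly independent.

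In the first factor of $J(\delta,\delta')$ we use the identity
\[
\Phi=\sum_{i=1}^r\Big(\prod_{j<i}f^\sharp\circ\psi_j\Big)\big((f-f^\sharp)\circ\psi_i\big)\Big(\prod_{j>i}f\circ\psi_j\Big),
\]
and in the second we write $\Phi=F-F^\sharp$. This expresses $J(\delta,\delta')$ as $2r$ sums of the type considered in Lemma \ref{l:gvn}. Each involves $2r$ functions of size $O(\log x)$ supported on $[H]$, one of which is $f-f^\sharp$. That lemma and \eqref{e:leng} with $A=5b$ give
\[
|J(\delta,\delta')|\ll D^2H^2(\log x)^{2r}\|f-f^\sharp\|_{U^{2r}[H]}\ll D^4x^2(\log x)^{2r-5b}.
\]
Since $D=(\log x)^b$, both contributions are $O(x^2(\log x)^{2r-b})$.
\end{proof}

\section{Proof of the arithmetic result}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{th:arith}]
By the Cauchy--Schwarz inequality, Lemma \ref{l:count}(ii) and Proposition \ref{p:conc},
\[
\Big|\sum_\gamma w(\gamma)\E_{\delta\in\Delta}(F-F^\sharp)(\delta u_1\gamma)\Big|\ll x^2(\log x)^{2n^2+r-b/2}=x^2(\log x)^{-\kappa-1}.
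\]
Comparing with Proposition \ref{p:struct}, we find for all large $x$ some $\delta\in\Delta$ with
\[
\sum_\gamma w(\gamma)F(\delta u_1\gamma)\gg x^2(\log x)^{-\kappa}.
\]
We have $F\ll(\log x)^r$. Applying Cauchy--Schwarz and Lemma \ref{l:count}(ii) once more, the number of non-zero terms in this sum is
\[
\gg x^2(\log x)^{-2\kappa-2r-4n^2}.
\]
Each of them gives an element $u=\delta u_1\gamma$ of $(u_0+q\OO_K)\cap\Omega$ with $|u|\ll Dx$. It satisfies (i) because $F(u)\ne0$, and (ii) because $w(\gamma)\ne0$.

The pair $(\psi_1(u),\psi_2(u))$ determines $u$. Discard the at most $H$ elements with $\psi_1(u)=\psi_2(u)$. The remaining ones are pairwise non-proportional, since a ratio of two distinct primes determines both primes. The theorem follows on choosing $x$ so that $x(\log x)^b$ is a small constant multiple of $T$.
\end{proof}

\subsection{Further discussions}\label{ss:further}
We close with two limitations of the argument.

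\subsubsection{Non-abelian splitting fields}
Condition (b) of Theorem \ref{th:main} is needed because Theorem \ref{th:leng} concerns all primes, so that we can control the Frobenius of $\psi_i(u)$ only through congruences. We expect that an analogue of \eqref{e:leng} for primes in a Chebotarev class would remove the word ``abelian''. It would then give Conjecture 9.1 of \cite{HW} over $\Q$ for one quadratic point and any number of rational points. We have not proved this.

\subsubsection{Other closed points}
The multipliers come from the torus in $\mathrm{PGL}_2$ that fixes $m_0$. A set of three or more geometric points has finite stabilizer. A second quadratic point, or a point of higher degree, therefore requires a different idea.

\appendix
\section{A Gowers norm estimate}

The following is a version of the generalized von Neumann inequality of \cite{GT}. We include the proof because we need polynomial dependence on the coefficients.

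\begin{lemma}\label{l:gvn}
Let $s\ge2$ and $B,H\in\N$. For $1\le j\le s$, let $\phi_j(\eta)=a_j\eta_1+b_j\eta_2+e_j$ have integer coefficients with $|a_j|,|b_j|\le B$, and suppose that $a_jb_k\ne a_kb_j$ for $j\ne k$. Let $g_1,\dots,g_s\colon\Z\to[-1,1]$ be supported on $[H]$. Then
\[
\Big|\sum_{\eta\in\Z^2}\prod_{j=1}^sg_j(\phi_j(\eta))\Big|\ll_sB^2H^2\|g_1\|_{U^s[H]}.
\]
\end{lemma}

\begin{proof}
Denote the sum by $I$. By Cramer's rule applied to $\phi_1$ and $\phi_2$, the summand is supported in a square of side $O(BH)$. For $2\le k\le s$ put $v_k=(b_k,-a_k)$ and $d_k=a_1b_k-b_1a_k\ne0$. Replace $\eta$ by $\eta+\sum_kh_kv_k$ and average over $h=(h_2,\dots,h_s)\in[H]^{s-1}$. This gives
\[
I=\sum_{\eta\in\mathcal Q}\E_h\prod_{j=1}^sg_j\Big(\phi_j\Big(\eta+\sum_kh_kv_k\Big)\Big),
\]
where $\mathcal Q$ is a square of $W\times W$ lattice points with $H\le W\ll_sBH$.

For $j\ge2$, the $j$-th factor does not depend on $h_j$. By $s-1$ applications of the Cauchy--Schwarz inequality, the inner average has absolute value at most $\Gamma(\phi_1(\eta))^{1/2^{s-1}}$, where
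\[
\Gamma(m)=\E_{h^0,h^1\in[H]^{s-1}}\ \prod_{\omega\in\{0,1\}^{s-1}}g_1\Big(m+\sum_kd_kh_k^{\omega_k}\Big)\ge0 .
\]
The form $\phi_1$ takes each value at most $W$ times on $\mathcal Q$. H\"older's inequality therefore gives
\begin{equation}\label{e:holder}
|I/W^2|^{2^{s-1}}\le W^{-1}\sum_{m\in\Z}\Gamma(m).
\end{equation}

Let $\rho$ be the probability distribution of the vector $(d_k(h_k^1-h_k^0))_k\in\Z^{s-1}$. Since every $d_k$ is non-zero, $\sum_e\rho(e)^2\le\max_e\rho(e)\le H^{-(s-1)}$. By Cauchy--Schwarz,
\[
\sum_m\Gamma(m)=\sum_{e\in\Z^{s-1}}\rho(e)\sum_m\prod_{\omega\in\{0,1\}^{s-1}}g_1(m+\omega\cdot e)\le H^{-(s-1)/2}\|g_1\|_{\tilde U^s}^{2^{s-1}}.
\]
As $\|1_{[H]}\|_{\tilde U^s}^{2^s}\le H^{s+1}$, the right-hand side is at most $H\|g_1\|_{U^s[H]}^{2^{s-1}}$. Inserting this in \eqref{e:holder} and using $H\le W$, we obtain $|I|\le W^2\|g_1\|_{U^s[H]}$.
\end{proof}

\begin{thebibliography}{99}

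\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \emph{Quadratic polynomials represented by norm forms}, Geom. Funct. Anal. 22 (2012).

\bibitem{BM} T. D. Browning and L. Matthiesen, \emph{Norm forms for arbitrary number fields as products of linear polynomials}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{BMS} T. D. Browning, L. Matthiesen and A. N. Skorobogatov, \emph{Rational points on pencils of conics and quadrics with many degenerate fibers}, Ann. of Math. 180 (2014).

\bibitem{BS} T. D. Browning and D. Schindler, \emph{Strong approximation and a conjecture of Harpaz and Wittenberg}, Int. Math. Res. Not. (2019).

\bibitem{CT90} J.-L. Colliot-Th\'el\`ene, \emph{Surfaces rationnelles fibr\'ees en coniques de degr\'e 4}, S\'eminaire de Th\'eorie des Nombres, Paris 1988--1989, Birkh\"auser, 1990.

\bibitem{CTS80} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles}, Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers 1979, Sijthoff \& Noordhoff, 1980.

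\bibitem{CTS82} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Sur le principe de Hasse et l'approximation faible, et sur une hypoth\`ese de Schinzel}, Acta Arith. 41 (1982).

\bibitem{CTSSD} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces I, II}, J. Reine Angew. Math. 373, 374 (1987).

\bibitem{CTSkSD} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov and P. Swinnerton-Dyer, \emph{Rational points and zero-cycles on fibred varieties: Schinzel's hypothesis and Salberger's device}, J. Reine Angew. Math. 495 (1998).

\bibitem{CTSD} J.-L. Colliot-Th\'el\`ene and P. Swinnerton-Dyer, \emph{Hasse principle and weak approximation for pencils of Severi--Brauer and similar varieties}, J. Reine Angew. Math. 453 (1994).

\bibitem{DSW} U. Derenthal, A. Smeets and D. Wei, \emph{Universal torsors and values of quadratic polynomials represented by norms}, Math. Ann. 361 (2015).

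\bibitem{DFKS} S. Donoso, A. Ferr\'e Moragues, A. Koutsogiannis and W. Sun, \emph{Partition regularity in imaginary quadratic rings of integers}, arXiv:2603.20497.

\bibitem{FH} N. Frantzikinakis and B. Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. 30 (2017).

\bibitem{FKM} N. Frantzikinakis, O. Klurman and J. Moreira, \emph{Partition regularity of Pythagorean pairs}, Forum Math. Pi 13 (2025).

\bibitem{GS} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.

\bibitem{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem{Ha} D. Harari, \emph{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. 75 (1994).

\bibitem{HSW} Y. Harpaz, A. N. Skorobogatov and O. Wittenberg, \emph{The Hardy--Littlewood conjecture and rational points}, Compos. Math. 150 (2014).

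\bibitem{HWW} Y. Harpaz, D. Wei and O. Wittenberg, \emph{Rational points on fibrations with few non-split fibres}, J. Reine Angew. Math. 791 (2022).

\bibitem{HW} Y. Harpaz and O. Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. 183 (2016).

\bibitem{Ir} A. J. Irving, \emph{Cubic polynomials represented by norm forms}, J. Reine Angew. Math. 723 (2017).

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, American Mathematical Society, 2004.

\bibitem{Ka} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986).

\bibitem{Le1} J. Leng, \emph{Improved quadratic Gowers uniformity for the M\"obius function}, arXiv:2212.09635.

\bibitem{Le2} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17995.

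\bibitem{Ma} L. Matthiesen, \emph{On the square-free representation function of a norm form and nilsequences}, J. Inst. Math. Jussieu 17 (2018).

\bibitem{SaSk} P. Salberger and A. N. Skorobogatov, \emph{Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. 63 (1991).

\bibitem{Sh} A. Shute, \emph{Polynomials represented by norm forms via the beta sieve}, preprint, 2022.

\bibitem{Sk} A. N. Skorobogatov, \emph{Descent on fibrations over the projective line}, Amer. J. Math. 118 (1996).

\bibitem{SS} A. N. Skorobogatov and E. Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. 231 (2023).

\bibitem{SD} P. Swinnerton-Dyer, \emph{Rational points on some pencils of conics with 6 singular fibres}, Ann. Fac. Sci. Toulouse Math. 8 (1999).

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \emph{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, arXiv:2107.02158.

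\end{thebibliography}

\end{document}
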